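\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\dbar}{\ensuremath{\overline\partial}}
\newcommand{\dbarstar}{\ensuremath{\overline\partial^*}}
\newcommand{\C}{\ensuremath{\mathbb{C}}}
\newcommand{\R}{\ensuremath{\mathbb{R}}}
\newcommand{\Z}{\ensuremath{\mathbb{Z}}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\tO}{\widetilde\Omega}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[]{Global regularity without exact regularity in the
$\dbar$-Neumann problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth bounded pseudoconvex domains in $\C^2$ on which the
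$\dbar$-Neumann operator and the Bergman projection are globally regular
but not exactly regular. Both operators map $W^{s+\epsilon}$ to $W^s$ for
all $s\ge0$ and $\epsilon>0$, yet neither preserves $W^1$. The proof rests
on the semi-classical behavior of a family of magnetic Schr\"odinger
operators.
\end{abstract}

\maketitle

\section{Introduction}

Consider a bounded pseudoconvex domain $\Omega\subset\C^n$ with $C^\infty$
boundary. We write $N$ for the $\dbar$-Neumann operator on $(0,1)$-forms,
that is, the inverse of $\dbar\dbarstar+\dbarstar\dbar$, and
$P=I-\dbarstar N\dbar$ for the Bergman projection. Either operator is called
\emph{globally regular} if it preserves smoothness up to the boundary, and
\emph{exactly regular} if it preserves the $L^2$-Sobolev space $W^s(\Omega)$
for every $s\ge0$. Global regularity of $P$ is the Condition R of Bell and
Ligocka \cite{BL80}.

Exact regularity implies global regularity, and every known method for
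proving global regularity in fact proves exact regularity. This is so for
compactness and property ($P$) \cite{KN65,Ca84}, for plurisubharmonic
defining functions \cite{BS91}, and for the more general conditions in
\cite{St08,KR24}. The two properties also fail together on the worm domains
of Diederich and Forn\ae ss \cite{DF77}. Following work of Kiselman
\cite{Ki91}, Barrett \cite{Ba92} disproved exact regularity there. Christ
\cite{Chr96} then disproved global regularity, by showing that on these
domains it would imply exact regularity. Whether this implication holds on
all smooth bounded pseudoconvex domains has remained open. Boas and Straube
single out the coincidence of the two properties as unexplained in
\cite[Section 3]{BS99}; see also \cite[Section 3]{Chr99} and the
introduction of \cite{KR24}.

In this paper, we show that the implication is false, already in $\C^2$. It
is false even if the loss of derivatives is assumed to be arbitrarily small.

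\begin{theorem}\label{main}
For every $s_0>1/2$ there is a smooth bounded pseudoconvex domain
$\Omega\subset\C^2$, with no analytic disc in its boundary, such that:
\begin{enumerate}
\item $P$ and $N$ map $W^{s+\epsilon}(\Omega)$ continuously into
$W^s(\Omega)$ for all $s\ge0$ and $\epsilon>0$. In particular, both are
globally regular.
\item For every $s\ge s_0$, neither $P$ nor $N$ maps $W^s(\Omega)$ into
itself.
\end{enumerate}
\end{theorem}

Thus no condition that yields exact regularity can characterize Condition R.
On these domains the estimate $\|Nf\|_s\le C\|f\|_s$ fails for every
$s\ge s_0$ even as an a priori estimate, whereas on the worm domains it holds
a priori for most $s$ \cite{Chr96}. To our knowledge, Theorem~\ref{main}
also gives the first smooth bounded pseudoconvex domains on which exact
regularity fails in the absence of boundary discs. This cannot happen for
Hartogs domains in $\C^2$ \cite{BS92}.

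Our starting point is the work of Matheos \cite{M97} and of Fu and Straube
\cite{FS02} on Hartogs domains $\{|w|<e^{-\phi(z)}\}$. There $N$ is compact
exactly when the groundstate energy of a Schr\"odinger operator with magnetic
field $n\Delta\phi$ tends to infinity with the frequency $n$. (For a recent
use of this correspondence in $\C^3$, see \cite{WYZ26}.) Christ and Fu
\cite{CF05} concentrated the field on many tiny discs. They showed that the
Aharonov--Bohm effect makes the energy large when the fluxes through the
discs are far from integers, but that for smooth $\phi$ there are always
exceptional frequencies at which the effect is weak. We borrow both ideas,
along with the arrangement of the discs on finer and finer lattices.

We place such a field on a Levi-flat piece of the boundary of a worm-like
domain, where one circuit of the core doubles the frequency. Irregularity
comes from the transport of energy along chains $\tau,2\tau,4\tau,\dots$ of
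frequencies. We choose the fluxes so that two kinds of frequency ranges
alternate. In ranges of the first kind, every chain meets the Aharonov--Bohm
effect at a fixed proportion of its steps. This gives part (1). In ranges of
the second kind, the powers of $2$ are exceptional and pass freely. These
ranges are arbitrarily long, which gives part (2).

Section 2 constructs the field. Section 3 studies a Dirichlet problem that
arises as a limit at the exceptional frequencies. The domain is defined in
Section 4, and Theorem~\ref{main} is proved in Section 5. A commutator
estimate is deferred to the appendix.

\section{Schr\"odinger operators}

Write $\zeta=x+iy$, $p=\log2$, and $\langle\tau\rangle=(1+\tau^2)^{1/2}$. Fix
a smooth nondecreasing function $\kappa$ on $\R$ that rises from $0$ to $1$,
with $\supp\kappa'\subset(0,p)$. The construction depends on a number
$R\ge1$ and an integer $k_*$. They will be taken large, in this order.

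The fluxes come from the following lemma. Its proof is a counting argument of
the kind used by Erd\H{o}s for Bernoulli convolutions \cite{E40}.

\begin{lemma}\label{digits}
For every large integer $\ell$ there is $\theta\in[1,2]\cap2^{-\ell}\Z$ such
that
\[
\sum_{j=0}^{\ell-1}\bigl(\sin^2(\pi2^j\xi)+\sin^2(\pi2^j\theta\xi)\bigr)
\ge\frac{\ell}{200}\qquad\text{for all }\xi\in[1,2).
\]
\end{lemma}

\begin{proof}
Call $\xi\in[1,4)$ sparse if its first $\ell+1$ binary digits after the point
show fewer than $\ell/100$ changes. If digits $j+1$ and $j+2$ differ, then
$\sin^2(\pi2^j\xi)\ge1/2$. So it suffices to find a $\theta$ that is not a
quotient of two sparse numbers. The sparse numbers are covered by
$6\sum_{j<\ell/100}\binom{\ell}{j}=O(2^{\ell/4})$ intervals of length
$2^{-\ell}$. Their quotients are covered by $O(2^{\ell/2})$ intervals of
length $O(2^{-\ell})$, and these contain only $O(2^{\ell/2})$ of the
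$2^\ell+1$ candidates.
\end{proof}

For $k\ge k_*$, let $q_k$ be the $k$-th prime, so that $k\le q_k\le k^2$. Set
\[
r_k=2^{-k^{12}},\qquad \ell_k=k^{13},\qquad n_k=3(\ell_1+\dots+\ell_{k-1}),
\]
and let $\theta_k$ be given by Lemma~\ref{digits} with $\ell=\ell_k$. Note
that $\ell_k/n_k\to0$. The \emph{holes of generation $k$} are the open discs
of radius $r_k$ about the points
\[
c=\frac{jp}{q_k}+\frac{il}{2q_k},\qquad j,l\in\Z,\quad q_k\nmid j.
\]
Such a hole lies in a strip $mp<x<(m+1)p$, $m\in\Z$. We assign to it the flux
$\mu_c=2^{m-n_k}$ if $l$ is even, and $\mu_c=2^{m-n_k}\theta_k$ if $l$ is odd.

Fix a smooth radial function $B\ge0$ of integral $2\pi$ that is positive
exactly on the open unit disc. Let
$B_k=\sum_c\mu_cr_k^{-2}B((\zeta-c)/r_k)$, summed over generation $k$. Then
$e^{-x}B_k$ is a smooth function on the torus $\C/(p\Z+i\Z)$. The elliptic
operator $e^{-x}\Delta e^x=(\partial_x+1)^2+\partial_y^2$ is invertible on
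this torus, because $(1+i\xi_1)^2\ne\xi_2^2$ for $\xi_1\in\R$ and
$\xi_2\in2\pi\Z$. Hence there is a real function $\phi_k$ with
$\Delta\phi_k=B_k$ such that $e^{-x}\phi_k$ is doubly periodic and
$\|e^{-x}\phi_k\|_{C^m}\le C_m2^{-n_k}r_k^{-m-2}$ for all $m$.

It follows that $\phi=\sum_{k\ge k_*}\phi_k$ is smooth and subharmonic, that
$\Delta\phi>0$ exactly on the union of the holes, and that
$\phi(\zeta+p)=2\phi(\zeta)$. The norm $\|e^{-x}\phi\|_{C^2}$ is as small as
we wish if $k_*$ is large. Moreover, $\phi_{>k}=\sum_{j>k}\phi_j$ satisfies
\begin{equation}\label{tail}
\lim_{k\to\infty}2^{n_k+2\ell_k}\|e^{-x}\phi_{>k}\|_{C^2}=0 .
\end{equation}

For $\tau\in\R$, let
$\nabla_\tau=(\partial_x+i\tau\phi_y,\ \partial_y-i\tau\phi_x)$ be the
magnetic gradient. Its groundstate energy on $D=(0,p)\times(-R,R)$ is
\[
\lambda(\tau)=\inf\{\|\nabla_\tau u\|^2:\ u\in C_0^\infty(D),\ \|u\|=1\}.
\]
We will use Kato's inequality and a standard consequence of integration by
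parts:
\begin{equation}\label{kato}
\bigl|\nabla|u|\bigr|\le|\nabla_\tau u|,\qquad
|\tau|\int\Delta\phi\,|u|^2\le\|\nabla_\tau u\|^2
\qquad(u\in C_0^\infty).
\end{equation}
In particular, $\lambda(\tau)\ge\lambda(0)>0$. With $\xi=2^{-n_k}|\tau|$, put
\[
m_k(\tau)=\bigl(\kappa(\log(2\xi))-\kappa(\log(2^{-\ell_k}\xi))\bigr)
\bigl(\sin^2(\pi\xi)+\sin^2(\pi\theta_k\xi)\bigr).
\]
The first factor equals $1$ for $1\le\xi\le2^{\ell_k}$, and it vanishes
outside the $k$-th \emph{window} $2^{n_k-1}\le|\tau|\le2^{n_k+\ell_k+1}$. The
windows are disjoint. The second factor measures how far the numbers
$\tau\mu_c$ of generation $k$ in $D$ are from being integers.

\begin{proposition}\label{AB}
$\displaystyle\lim_{k\to\infty}\ \sup_\tau\, m_k(\tau)^2/\lambda(\tau)=0$.
\end{proposition}

\begin{proof}
Suppose not. Along a subsequence there are then $\tau=\tau(k)$ and
$u_k\in C_0^\infty(D)$ with $m_k(\tau)\ge\delta>0$, $\|u_k\|=1$, and
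$\|\nabla_\tau u_k\|\le C$. By \eqref{kato}, we may assume that $|u_k|$
converges in $L^2(D)$ to a function $f$ of norm one that vanishes on every
hole.

For one of the two parities of $l$, the centers $c$ of generation $k$ in
$0<x<p$ have $\tau\mu_c$ at distance at least $\delta'$ from $\Z$, where
$\delta'>0$ depends only on $\delta$. The discs of radius $1/q_k$ about these
centers cover $D$ with bounded overlap. We call those that meet $D$ cells.

Put $d_k=1/(8q_k^2)$. Distinct centers of generation at most $k$ are at least
$4d_k$ apart. Call a hole large if its radius is at least $d_k$, and call a
cell good if it meets no large hole. Only $O(\log k)$ large holes meet a
cell. So the part of $D$ that lies neither in a hole nor in a good cell has
area $O(q_k^{-1}\log k)$.

Let $Z$ be a good cell with center $c$, and let $A=\{d_k<|\zeta-c|<2d_k\}$. A
circle about $c$ in $A$ bounds a disc that contains the hole at $c$ and meets
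no other hole of generation at most $k$. By \eqref{tail}, the integral of
$\tau\Delta\phi/2\pi$ over this disc is $\tau\mu_c+o(1)$. A change of gauge
and a Fourier expansion on each such circle give the Aharonov--Bohm
inequality
\[
\int_A|u_k|^2\lesssim d_k^2\int_A|\nabla_\tau u_k|^2
\]
(see \cite{LW99} and \cite[Section 3]{CF05}). Integrating along rays from $c$,
we obtain
\begin{align*}
\int_Z|u_k|^2&\lesssim q_k^{-2}\Bigl(d_k^{-2}\int_A|u_k|^2
+\log q_k\int_Z\bigl|\nabla|u_k|\bigr|^2\Bigr)\\
&\lesssim q_k^{-2}\log q_k\int_Z|\nabla_\tau u_k|^2 .
\end{align*}
Thus the integral of $|u_k|^2$ over the union of the good cells tends to zero.
Hence $f$ also vanishes outside the holes, a contradiction.
\end{proof}

We now construct the weights that will replace $\langle\tau\rangle^s$ in the
Sobolev estimates. They must be invariant under
$(x,\tau)\mapsto(x+p,\tau/2)$, so they have to vary with $x$. We let them do
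so only where Proposition~\ref{AB} applies. Fix a positive integer $s$. For
$k_*\le k_0\le J$, define
\begin{equation}\label{defb}
b(x,\tau)=3sp\sum_{k=k_0}^J\ell_k\,
\frac{\sum_{j\in\Z}\kappa(x-jp)\,m_k(2^j\tau)}{\sum_{j\in\Z}m_k(2^j\tau)},
\qquad b(x,0)=0 .
\end{equation}

\begin{lemma}\label{weight}
The function $b$ is smooth, and $b(x+p,\tau/2)=b(x,\tau)$. For $0\le x\le p$
the following hold, with constants in (1)--(3) independent of $k_0$ and $J$.
\begin{enumerate}
\item $b=0$ for $|\tau|\le2^{n_{k_0}-1}$, $b$ is constant for large $|\tau|$,
and $1\le e^b\le C\langle\tau\rangle^{s+1}$.
\item $|\partial_\tau^jb|\le C_\epsilon\langle\tau\rangle^{\epsilon-j}$ for
$j=1,2$ and every $\epsilon>0$.
\item $|b_x|\le C\kappa'(x)\sum_{k\ge k_0}m_k(\tau)$.
\item As $J\to\infty$, $e^b$ increases to a limit that is at least
$c(k_0)\langle\tau\rangle^{s-1}$, with $c(k_0)>0$.
\end{enumerate}
\end{lemma}

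\begin{proof}
The invariance follows by shifting $j$. The denominator in \eqref{defb} is
unchanged when $\tau$ is doubled, so by Lemma~\ref{digits} it is at least
$\ell_k/200$ for all $\tau\ne0$. For $0\le x\le p$, the numerator equals
$\kappa(x)m_k(\tau)+\sum_{j<0}m_k(2^j\tau)$. This gives (3). It also shows
that the $k$-th quotient is $0$ below the $k$-th window and $1$ above it.
Therefore
\[
2^{s(n_k-n_{k_0})}\le e^b\le2^{sn_{k+1}}\quad\text{if }
2^{n_k-1}\le|\tau|\le2^{n_{k+1}-1},\ k_0\le k\le J.
\]
Since $n_{k+1}/n_k\to1$, we get (1) and (4). Finally, each sum over $j$ has
$O(\ell_k)$ nonzero terms, and
$|(\tau\partial_\tau)^jm_k|\lesssim2^{j\ell_k}$. So
$|\partial_\tau^jb|\lesssim\ell_k2^{j\ell_k}|\tau|^{-j}$ in the $k$-th window,
and (2) follows from $\ell_k/n_k\to0$.
\end{proof}

\section{Some potential theory}

In this section we work on $\C\times\R$, with coordinates $(\zeta,t)$ and
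Lebesgue measure. Let
\[
X=\partial_x+\phi_y\partial_t,\qquad Y=\partial_y-\phi_x\partial_t,\qquad
L=\tfrac12(X-iY)=\partial_\zeta+i\phi_\zeta\partial_t ,
\]
and write $\nabla_b=(X,Y)$. Put $\psi_0=y^2+e^{-2x}(t^2+\phi^2)-R^2$ and
\[
\Sigma=\{(\zeta,t):\ \psi_0\le0,\ \Delta\phi(\zeta)=0\}.
\]
This closed set will cover the set of weakly pseudoconvex boundary points. Its
part over a bounded range of $x$ is bounded. The map
$\gamma(\zeta,t)=(\zeta+p,2t)$ preserves $X$, $Y$, and $\Sigma$, and it
doubles the measure. We call $S_j=\{jp<x<(j+1)p\}$ the $j$-th slab.

Although $\Sigma$ has empty interior, it carries a Dirichlet problem, much as
the finely open sets in \cite[Section 3]{FS02} do. Let $\cH$ be the space of
$u\in L^2(\C\times\R)$ that vanish almost everywhere off $\Sigma$ and satisfy
$Lu\in L^2(\C\times\R)$ in the sense of distributions.

\begin{lemma}\label{space}
For $u\in\cH$ we have $\|\nabla_bu\|=2\|Lu\|$ and $\|u\|\le4R\|Lu\|$. Thus
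$\cH$ is a Hilbert space with norm $\|Lu\|$. Its compactly supported elements
are dense.
\end{lemma}

\begin{proof}
Cutting off in $x$ proves the density, so we may assume that $u$ has compact
support. Mollification in $t$ commutes with $X$ and $Y$. It produces functions
that lie in $W^1$, by the ellipticity of $\partial_\zeta$, and that vanish
where $\Delta\phi>0$ or $|y|>R$. For these,
\[
4\|Lu\|^2=\|\nabla_bu\|^2+i([X,Y]u,u)=\|\nabla_bu\|^2,
\]
because $[X,Y]=-\Delta\phi\,\partial_t$. Also
$\|u\|^2=-2\re(yYu,u)\le2R\|Yu\|\,\|u\|$. Now pass to the limit.
\end{proof}

By Friedrichs' lemma, functions with $u,\nabla_bu\in L^2_{loc}$ are local
limits of smooth functions in the corresponding norm. So the chain rule and
truncations are available, as in ordinary Sobolev spaces.

The next proposition says that the holes are too small to force rapid decay of
solutions.

\begin{proposition}\label{slow}
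Let $1/2<\sigma<1$. If $R$ and then $k_*$ are large enough, the following
holds. Suppose that $u\in\cH$ satisfies
\begin{equation}\label{dirichlet}
(Lu,L\eta)=\bigl(\kappa'(x)-\kappa'(x+p),\eta\bigr)
\end{equation}
for all compactly supported $\eta\in\cH$. Then neither $e^{\sigma x}u$ nor
$e^{\sigma x}Lu$ is in $L^2$.
\end{proposition}

\begin{proof}
Fix $0<a<\sigma-1/2$. We first construct a function $h\ge0$ in $W^1_{loc}$
that vanishes off $\Sigma$ and satisfies
\begin{equation}\label{sub}
h\circ\gamma=2^ah,\qquad(\kappa',h)>0,\qquad(X^2+Y^2)h\ge0 .
\end{equation}

Let $g(y)=\exp(-a^2y^2/8)$, so that $g''=\frac{a^2}4(\frac{a^2y^2}4-1)g$. The
function $a^2(g-\frac14)+g''$ is positive on the compact set
$\{g\ge\frac14\}$. Indeed, it is at least $a^2g/4$ where $g\ge\frac12$, and
$g''>0$ where $g\le\frac12$. Set
\[
h_0=e^{ax}\bigl(g(y)-\tfrac14\bigr)-(t^2+\delta^2e^{2x})^{a/2}.
\]
We have $\partial_x^2(t^2+\delta^2e^{2x})^{a/2}\le2a\delta^ae^{ax}$. So we can
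fix $\delta>0$ and $c_0>0$ such that $h_0>0$ on the $x$-axis and
$(\partial_x^2+\partial_y^2)h_0\ge2c_0e^{ax}$ on $\{h_0\ge0\}$. On this set,
$y$ and $e^{-x}t$ are bounded. Choose $R$ so that $y^2+e^{-2x}t^2<R^2-1$
there. If $k_*$ is large, then $\|e^{-x}\phi\|_{C^2}$ is small, and so
\[
\psi_0<0\quad\text{and}\quad(X^2+Y^2)h_0>c_0e^{ax}
\]
on an open set $O$ containing $\{h_0\ge0\}$.

Next we remove the holes. Take $\vartheta\in C_0^\infty(\{|\zeta|<1/2\})$ with
$\vartheta\ge0$ and $\vartheta=1$ for $|\zeta|\le1/4$. Define
\[
V(\zeta)=2\sum_ce^{a\re c}\,\vartheta(\zeta-c)
\min\Bigl\{1,\frac{\log|\zeta-c|}{\log r(c)}\Bigr\},
\]
where $c$ runs over all centers and $r(c)$ is the radius of the hole. Apart
from the factor $e^{a\re c}$, a term of generation $k$ has $W^1$ norm
$O(k^{-6})$, and its Laplacian is bounded above by $Ck^{-12}$. A unit disc
contains $O(k^4)$ centers of generation $k$. Hence $V=O(1/k_*)$ in
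$W^1_{loc}$, and $\Delta V\le Ck_*^{-1}e^{ax}$ as distributions. Also
$V\ge0$, $V(\zeta+p)=2^aV(\zeta)$, and $V\ge e^{ax}>h_0$ over the holes.

Put $h=\max\{h_0-V,0\}$. It vanishes off $\Sigma$, and for large $k_*$ it has
the first two properties in \eqref{sub}. For large $k_*$ we also have
$(X^2+Y^2)(h_0-V)\ge0$ on $O$. Test this inequality against
$\eta\min\{h/\epsilon,1\}$, where $0\le\eta\in C_0^\infty(\C\times\R)$, and
let $\epsilon\to0$. The result is $(\nabla_bh,\nabla_b\eta)\le0$, which is the
third property.

Now let $u$ satisfy \eqref{dirichlet}. If $e^{\sigma x}Lu\in L^2$, apply
Lemma~\ref{space} to $\exp(\sigma\bar\zeta-\epsilon\bar\zeta^2)u$ and let
$\epsilon\to0$. This shows that $e^{\sigma x}u\in L^2$. It therefore suffices
to derive a contradiction from $e^{\sigma x}u\in L^2$.

Let $G\in\cH$ solve $(LG,L\eta)=(\kappa',\eta)$ for all $\eta\in\cH$. By
Lemma~\ref{space}, this means $(\nabla_bG,\nabla_b\eta)=4(\kappa',\eta)$. So
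$G$ is real, and testing against its negative part gives $G\ge0$. By
uniqueness, $u=G-G\circ\gamma$. Since $\|G\circ\gamma^j\|=2^{-j/2}\|G\|$, we
have $G=\sum_{j\ge0}u\circ\gamma^j$. Since
$\|e^{\sigma x}(u\circ\gamma^j)\|=2^{-j(\sigma+1/2)}\|e^{\sigma x}u\|$, it
follows that $e^{\sigma x}G\in L^2$.

For $j\ge1$, let $\kappa_j(x)=\kappa(x+jp)-\kappa(x-jp)$. Then
$\kappa_jh\in\cH$, and
\begin{align*}
4(\kappa',h)&=(\nabla_bG,\nabla_b(\kappa_jh))\\
&=(\nabla_b(\kappa_jG),\nabla_bh)-(G,\,2\kappa_j'Xh+\kappa_j''h).
\end{align*}
The first term on the last line is nonpositive, by \eqref{sub}. The second is
an integral over $S_j\cup S_{-j}$. The $L^2$ norms of $h$ and $Xh$ on
$S_{\pm j}$ are $O(2^{\pm j(a+1/2)})$. The norm of $G$ is $O(2^{-j\sigma})$ on
$S_j$ and is bounded on $S_{-j}$. So the second term tends to zero as
$j\to\infty$. This contradicts $(\kappa',h)>0$.
\end{proof}

\section{The domain}

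Let $\omega=t+iv$. The map
\[
\Pi(\zeta,\omega)=(z,w)=(e^{2\pi i\zeta/p},\ e^{-\zeta}\omega)
\]
is a covering of $(\C\setminus\{0\})\times\C$ by $\C^2$. Its deck group is
generated by $\gamma(\zeta,\omega)=(\zeta+p,2\omega)$. Let $\chi$ be the smooth
function that vanishes on $(-\infty,0]$ and has $\chi'(r)=e^{r-1/r}$ for
$r>0$. Note that $\chi''\ge\chi'$. Put
\[
\psi=y^2+|w|^2-R^2,\qquad\rho=\phi(\zeta)-v+e^x\chi(\psi).
\]
Then $\psi\circ\gamma=\psi$ and $\rho\circ\gamma=2\rho$. We define
\[
\tO=\{\rho<0\},\qquad\Omega=\Pi(\tO),\qquad K=b\Omega\cap\{\psi\le0\}.
\]
The preimage of $K$ is $\{v=\phi,\ \psi_0\le0\}$, and there $\rho$ agrees with
$\phi-v$ to infinite order.

\begin{lemma}\label{domain}
For large $k_*$, $\Omega$ is a smooth bounded pseudoconvex domain. Its Levi
form is bounded below by a positive multiple of $\chi'(\psi)$, so it is
strictly pseudoconvex off $K$. Its boundary contains no analytic disc.
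\end{lemma}

\begin{proof}
In the coordinates $x\in\R/p\Z$, $y$, and $w'=e^{iy}w$, we have
\[
e^{-x}\rho=e^{-x}\phi+\bigl(\chi(y^2+|w'|^2-R^2)-\im w'\bigr).
\]
The function in parentheses is convex in $(y,w')$, tends to infinity at
infinity, and takes the value $-1$. The term $e^{-x}\phi$ is small in $C^1$.
So $\Omega$ is smoothly bounded, relatively compact in
$(\C\setminus\{0\})\times\C$, and diffeomorphic to the product of a circle and
a ball.

Write $H_f$ for the complex Hessian of $f$. Then
$H_\psi=\frac12|d\zeta|^2+|dw|^2$ and $|\partial x|^2=\frac14|d\zeta|^2$.
Since $\phi$ is subharmonic,
\begin{align*}
e^{-x}H_\rho&\ge\chi'H_\psi+\chi''|\partial\psi|^2
-2\chi'|\partial\psi||\partial x|+\chi|\partial x|^2\\
&\ge\chi'(\psi)\bigl(\tfrac14|d\zeta|^2+|dw|^2\bigr).
\end{align*}
This proves the statements about the Levi form. On $K$, the Levi form is a
positive multiple of $\Delta\phi$. An analytic disc in $b\Omega$ would
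therefore lift to $\{v=\phi,\ \Delta\phi=0\}$. The holes are dense, so $\zeta$
is constant on the disc. Then so is $v$, and hence so is $\omega$.
\end{proof}

On $\{\psi_0=0\}$ we have $(yY-X)\psi_0=2R^2+O(\|e^{-x}\phi\|_{C^1})$, with a
constant depending on $R$. We take $k_*$ so large that
\begin{equation}\label{edge}
L\psi_0\ne0\quad\text{on }\{\psi_0=0\}.
\end{equation}

\section{Proof of Theorem 1}

We may assume that $s_0<1$. Fix $\sigma\in(1/2,s_0)$, and choose $R$ and $k_*$
so that Proposition~\ref{slow}, Lemma~\ref{domain}, and \eqref{edge} hold.

\subsection*{Proof of part (1)}
Write $\cD=\dbar\oplus\dbarstar$ on $(0,1)$-forms, and let
$\cQ=\dom\dbar\cap\dom\dbarstar$. Forms smooth up to the boundary are dense in
$\cQ$, and $\|\beta\|\lesssim\|\cD\beta\|$ on $\cQ$. Away from $K$, the
subelliptic estimate of order $1/2$ holds. Consequently, if
$\eta\in C^\infty(\overline\Omega)$ vanishes near $K$, then $\eta N$,
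$\eta\cD N$, and $\eta P$ are bounded on every $W^m(\Omega)$. These classical
facts are reviewed in \cite[Sections 2 and 4]{BS99}.

\smallskip
\emph{Step 1. The problem near $K$.}
Since $\rho_v=-1$ over $K$, the functions $(x,y,t,\rho)$ are coordinates on the
preimage of a neighborhood $U$ of $K$ in $\overline\Omega$. In these
coordinates $\gamma(x,y,t,\rho)=(x+p,y,2t,2\rho)$. We regard functions with
compact support in $U$ as $\gamma$-invariant functions on the half-space
$\{\rho\le0\}\subset\R^4$. Norms of invariant functions are taken over
$0\le x\le p$, with the invariant measure $e^{-2x}dx\,dy\,dt\,d\rho$. We write
$D_t=-i\partial_t$.

Consider the invariant vector fields
\[
V_1=\partial_\zeta-(\rho_\zeta/\rho_\omega)\partial_\omega,\qquad
V_2=\overline{V_1},\qquad
V_3=(e^x/\rho_{\bar\omega})\partial_{\bar\omega}.
\]
In the new coordinates they become
\[
V_1=\partial_\zeta+c_1\partial_t,\qquad
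V_2=\partial_{\bar\zeta}+c_2\partial_t,\qquad
V_3=e^x\partial_\rho+c_3\partial_t .
\]
Up to smooth multiples of $\chi(\psi)$ and $\chi'(\psi)$, the coefficients
$c_1,c_2,c_3$ equal $i\phi_\zeta$, $-i\phi_{\bar\zeta}$, $ie^x$, which do not
depend on $t$. Hence $V_1=L$ where $\psi\le0$, and
\begin{equation}\label{ct}
|\partial_tc_j|^2\lesssim\chi'(\psi).
\end{equation}
By \eqref{edge}, we may shrink $U$ so that $V_1\psi\ne0$ on $U\cap\{\psi=0\}$.

Write $(0,1)$-forms as pairs $\beta=(\beta_1,\beta_2)$ in an orthonormal frame
whose second member is proportional to $\dbar\rho$. We multiply the
coefficients of all forms by the square root of the volume density, so that the
Euclidean $L^2$ norm becomes the norm fixed above. The boundary condition for
$\dom\dbarstar$ is $\beta_2=0$ at $\rho=0$. Let $V_1,V_2,V_3$ act
componentwise, and put $V_0\beta=\beta$ and
$V_4\beta=(0,e^x\partial_t\beta_2)$. Then $\cD=\sum_{j=0}^4M_jV_j$ with smooth
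matrices $M_j$.

Choose real $\eta_0,\eta_1\in C_0^\infty(U)$ with $\eta_0=1$ near $K$ and
$\eta_1=1$ near $\supp\eta_0$. We cut off the $c_j$ and $M_j$ outside a
neighborhood of $\supp\eta_1$, so that all operators are defined on the whole
half-space. For $0<\epsilon_0\le1/2$, set
\[
|||\beta|||=\sum_{j=0}^4\|V_j\beta\|
+\sum_{j=1}^3\|\langle D_t\rangle^{\epsilon_0}(\beta\,\partial_tc_j)\|.
\]
If $\epsilon_0$ is small enough, then
\begin{equation}\label{max}
|||\beta|||\lesssim\|\cD\beta\|\qquad
\text{for }\beta\in\cQ,\ \supp\beta\subset\supp\eta_1 .
\end{equation}
For the first sum, this is the maximal estimate in $\C^2$ \cite{D78}, together
with the $W^1$ estimate for the normal component. For the second sum, we use
Kohn's theorem that the Levi determinant is a subelliptic multiplier and that
the multipliers form a real radical ideal
\cite[Theorem 1.21 and Proposition 4.7]{K79}. It implies that if $g$ is smooth
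and $|g|^2$ is bounded by a multiple of the Levi form, then locally some
tangential Sobolev norm of $g\beta$ of positive order is bounded by
$C\|\cD\beta\|$. By \eqref{ct} and the Hessian estimate in
Lemma~\ref{domain}, this applies to $g=\partial_tc_j$.

\smallskip
\emph{Step 2. The weight almost commutes with $\cD$.}
Fix an integer $s\ge4$, and let $\Lambda=\exp b(x,D_t)$, with $b$ as in
\eqref{defb}. By Lemma~\ref{weight}, $\Lambda$ acts on invariant functions. It
is self-adjoint and preserves the boundary condition. We write $b_x$ for the
multiplier $b_x(x,D_t)$, which is bounded uniformly in $k_0$ and $J$. In the
rest of the proof of part (1), $o(1)$ denotes a quantity that tends to zero as
$k_0\to\infty$, uniformly in $J$ and in the forms involved. The following lemma
is proved in the appendix.

\begin{lemma}\label{comm}
Let $c$ and the entries of the matrices $A_0,\dots,A_4$ be smooth invariant
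functions that are constant outside a compact set modulo $\gamma$. Let
$A=\sum A_jV_j$. Then
\begin{align}
\|\langle D_t\rangle^{1/2}(\Lambda^{\pm1}c\Lambda^{\mp1}-c)\beta\|
&\le o(1)\|\beta\|,\label{comm0}\\
\|(\Lambda^{\pm1}A\Lambda^{\mp1}-A)\beta\|
&\le C\|b_x\beta\|+o(1)|||\beta|||.\label{comm1}
\end{align}
\end{lemma}

The term $b_x\beta$ is the one caused by the winding of the boundary. We claim
that it too is small:
\begin{equation}\label{small}
\|b_x\beta\|\le o(1)\|\cD\beta\|\qquad
\text{for }\beta\in\cQ,\ \supp\beta\subset\supp\eta_1 .
\end{equation}
Given a small $\delta>0$, use a partition of unity in $\psi$ to write
$\beta=\beta^-+\beta^0+\beta^+$, with supports in $\{\psi<0\}$,
$\{|\psi|<\delta\}$, and $\{\psi>0\}$.

Near each point of $U\cap\{\psi=0\}$, one of the tangential fields $\re V_1$,
$\im V_1$ is transverse to $\{\psi=0\}$. The one-dimensional Sobolev inequality
along its integral curves, together with \eqref{max}, gives
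$\|b_x\beta^0\|\lesssim\|\beta^0\|\le C\delta^{1/2}\|\cD\beta\|$, with $C$
independent of $\delta$.

The form $\beta^+$ is supported away from $K$, and $b_x$ vanishes at frequencies
below $2^{n_{k_0}-1}$. So
$\|b_x\beta^+\|\le o(1)\|\langle D_t\rangle^{1/2}\beta^+\|
\le o(1)C_\delta\|\cD\beta\|$.

On the support of $\beta^-$ we have $V_1=L$ and $V_2=\bar L$. Take the Fourier
transform in $t$. For fixed $\tau$ and $\rho$, the transform of
$\kappa'\beta^-$ has compact support in $D$, and $(X,Y)$ becomes $\nabla_\tau$.
By Lemma~\ref{weight}(3), Proposition~\ref{AB}, and \eqref{max},
\[
\|b_x\beta^-\|^2\lesssim\sup_{k\ge k_0,\,\tau}\frac{m_k(\tau)^2}{\lambda(\tau)}
\sum_{j=1}^2\|V_j(\kappa'\beta^-)\|^2\le o(1)C_\delta\|\cD\beta\|^2 .
\]
Since $\delta$ is arbitrary, \eqref{small} follows.

\smallskip
\emph{Step 3. The energy estimate.}
Let $f$ be a $(0,1)$-form in $W^{s+1}(\Omega)$, and let $u=\eta_0Nf$. Then
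\begin{equation}\label{weak}
(\cD u,\cD\beta)=(g_0,\beta)+(g_1,\cD\beta)\qquad(\beta\in\cQ),
\end{equation}
where $g_0=\eta_0f-[\cD,\eta_0]^*\cD Nf$ and $g_1=[\cD,\eta_0]Nf$. The matrix
$[\cD,\eta_0]$ vanishes near $K$. So by Lemma~\ref{weight}(1),
\[
\|\Lambda g_0\|+\|\Lambda g_1\|\lesssim\|g_0\|_{s+1}+\|g_1\|_{s+1}
\lesssim\|f\|_{s+1}.
\]

Put $\tilde u=\Lambda u$. For fixed $J$, $\Lambda$ is a constant plus a smooth
multiplier with compact support in $\tau$, so it is bounded in the norm
$|||\cdot|||$. By \eqref{max} and the density of smooth forms,
$|||\tilde u|||$ is finite, and $\eta_1\tilde u$ and $\eta_1\Lambda\tilde u$
belong to $\cQ$. Thus no regularity of $Nf$ is assumed in what follows.

We have $(1-\eta_1)\tilde u=(\Lambda\eta_1\Lambda^{-1}-\eta_1)\tilde u$. So
\eqref{comm0} gives
\begin{equation}\label{outside}
\|\langle D_t\rangle^{1/2}(1-\eta_1)\tilde u\|\le o(1)\|\tilde u\|.
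\end{equation}
Together with \eqref{small} for $\eta_1\tilde u$, this yields
$\|b_x\tilde u\|\le o(1)|||\tilde u|||$. Hence, for each $A$ as in
Lemma~\ref{comm},
\begin{equation}\label{errors}
\|(\Lambda^{\pm1}A\Lambda^{\mp1}-A)\tilde u\|\le o(1)|||\tilde u|||.
\end{equation}
Apply this to $A=V_j\circ(1-\eta_1)$, which annihilates
$\Lambda^{-1}\tilde u=u$. With \eqref{outside}, we find
$|||(1-\eta_1)\tilde u|||\le o(1)|||\tilde u|||$. Now \eqref{max} for
$\eta_1\tilde u$ shows that $|||\tilde u|||\lesssim\|\cD\tilde u\|$ when $k_0$
is large.

Take $\beta=\eta_1\Lambda\tilde u$ in \eqref{weak}. Since $\eta_1=1$ near the
supports of $u$, $g_0$, and $g_1$, we obtain
\[
(\Lambda\cD\Lambda^{-1}\tilde u,\ \Lambda^{-1}\cD\Lambda\tilde u)
=(\Lambda g_0,\tilde u)+(\Lambda g_1,\ \Lambda^{-1}\cD\Lambda\tilde u).
\]
By \eqref{errors}, the left side is $\|\cD\tilde u\|^2+o(1)|||\tilde u|||^2$,
and the right side is at most $C\|f\|_{s+1}|||\tilde u|||$ in modulus. Fix $k_0$
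large. Then $\|\Lambda\cD u\|\lesssim|||\tilde u|||\lesssim\|f\|_{s+1}$,
uniformly in $J$. Letting $J\to\infty$ and using Lemma~\ref{weight}(4), we
conclude that
\begin{equation}\label{tang}
\|\langle D_t\rangle^{s-1}\cD(\eta_0Nf)\|\lesssim\|f\|_{s+1}.
\end{equation}

\smallskip
\emph{Step 4. Sobolev estimates.}
Let $g\in W^{s+2}(\Omega)$ and $F=Pg=g-\dbarstar N\dbar g$. By \eqref{tang}, the
derivatives $\partial_t^jF$, $j\le s-1$, are square integrable near $K$. On
holomorphic functions, the field $\partial_t$ of the new coordinates acts as
$(1+i\partial_tv)\partial_\omega$. So $\partial_\omega^{s-1}F$ is square
integrable near $K$, with norm $O(\|g\|_{s+2})$.

If $(\zeta,\omega)\in\tO$ lies over a point close to $K$, $0\le x\le p$, and
$r_0$ is small, then $(\zeta,\omega+ir)$ has distance $\gtrsim r$ from the
boundary for $0<r\le r_0$. By the Cauchy estimates, the derivatives of order $m$
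of $\partial_\omega^{s-1}F$ are $O(r^{-m-2}\|g\|_{s+2})$ at that point. Apply
Taylor's formula along this segment, starting from $r=r_0$. The integral
remainder carries the factor $r^{s-2}$. Hence the derivatives of $F$ of order
$m\le s-4$ are $O(\|g\|_{s+2})$ near $K$. Together with the estimates away from
$K$, this shows that
\[
P:W^{m+6}(\Omega)\to W^m(\Omega)\quad\text{is bounded for all integers }m\ge0 .
\]

We pass to $N$ by the method of Boas and Straube \cite{BS90}. The
$\dbar$-Neumann operator $N_2$ on $(0,2)$-forms solves a Dirichlet problem and
gains two derivatives. So the projection $P_1=I-\dbarstar N_2\dbar$ onto the
closed $(0,1)$-forms is exactly regular. Let $N_T$ and $S_T=\dbarstar_TN_T$ be
the $\dbar$-Neumann operator and the canonical solution operator for the weight
$e_T=\exp(-T|z|^2-T|w|^2)$. By Kohn's theorem \cite{K73}, they are bounded on
any given finite range of Sobolev spaces if $T$ is large. The unweighted adjoint
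$S_T^*=e_TN_T\dbar e_T^{-1}$ then loses at most one derivative. We have
$\dbarstar N=(I-P)S_TP_1$, and therefore
\begin{align*}
N&=(\dbarstar N)^*(\dbarstar N)+\dbarstar N_2^2\dbar\\
&=P_1S_T^*(I-P)S_TP_1+\dbarstar N_2^2\dbar .
\end{align*}
So $N$, like $P$, maps $W^{m+7}$ to $W^m$ for all $m$. Interpolation with the
$L^2$ bound shows that both operators map $W^{s+7s/m}$ to $W^s$ for all real
$s\in[0,m]$. Since $m$ is arbitrary, part (1) follows.

\subsection*{Proof of part (2)}
Suppose that $P$ or $N$ preserves $W^s$ for some $s\ge s_0$. By the closed graph
theorem and interpolation, that operator is bounded on $W^{s_0}$. As in
Barrett's proof \cite{Ba92}, we transfer this bound to a limit problem. We use
oscillation at the exceptional frequencies
\[
\tau=\tau_k=2^{n_k+2\ell_k}
\]
in place of his dilations. From now on we work in the coordinates
$(\zeta,\omega)$, and all limits are taken as $k\to\infty$. Let
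$\nu=v-\phi(\zeta)$; this function is positive on $\tO$. We extend $L$ to $\C^2$
as $\partial_\zeta+2i\phi_\zeta\partial_\omega$, so that $L\nu=0$.

\smallskip
\emph{Step 1. Holomorphic functions that concentrate on $\Sigma$.}
For each hole, subtract $\mu_c\log|\zeta-c|$ from the logarithmic potential of
the corresponding term of $\Delta\phi$. That term is radial, so the difference
is positive in the hole and vanishes, with its gradient, outside the hole. Let
$\Gamma_k$ be the sum of these differences over the generations up to $k$. The
Laplacian of $\tau(\phi-\phi_{>k}-\Gamma_k)$ is a locally finite sum of point
masses $2\pi\tau\mu_c$. In the half-plane $x>-\ell_kp$, all these numbers
$\tau\mu_c$ are positive integers, because $\theta_j\in2^{-\ell_j}\Z$. So there
is a holomorphic function $Q_k$ on this half-plane with
$\log|Q_k|=\tau(\phi-\phi_{>k}-\Gamma_k)$. Put
\[
E_k=\sqrt{2\tau}\,Q_k(\zeta)e^{i\tau\omega},\qquad\text{so that}\quad
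|E_k|=\sqrt{2\tau}\,e^{-\tau(\nu+\Gamma_k+\phi_{>k})}.
\]
Over any bounded range of $x$, the following hold.
\begin{itemize}
\item[(a)] $|E_k|\le(1+o(1))\sqrt{2\tau}\,e^{-\tau\nu}$ and
$|\nabla E_k|\lesssim\tau^{3/2}e^{-\tau\nu}$.
\item[(b)] If $\zeta$ is in no hole, then
$LE_k=-2\tau(\partial_\zeta\phi_{>k})E_k=o(1)E_k$, uniformly.
\item[(c)] The integral of $|E_k|^2dv$ over the fiber of $\tO$ above $(\zeta,t)$
converges boundedly to $1_\Sigma(\zeta,t)$.
\end{itemize}
Here (a) follows from \eqref{tail} and the Cauchy estimates on balls of radius
$1/\tau$. For (b), use $Q_k'/Q_k=2\partial_\zeta\log|Q_k|$ and \eqref{tail}. For
(c), note that above $\Sigma$ we have $\Gamma_k=0$, and the fiber contains a
fixed interval $0<\nu<\nu_0$. Above a hole, $\tau\Gamma_k\to\infty$. Where
$\psi_0>0$, $\nu$ has a positive lower bound on the fiber.

Let $\mathcal J$ be the holomorphic Jacobian determinant of $\Pi$. It depends
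only on $\zeta$, and $\mathcal J\circ\gamma=\mathcal J/2$. If $H$ is a function
on $\tO$ that vanishes for large $|x|$, let $\Pi_*H$ be the function on $\Omega$
obtained by summing $H/\mathcal J$ over preimages. Then
\begin{equation}\label{push}
(g,\Pi_*H)_\Omega=(\mathcal J\cdot(g\circ\Pi),H)_{\tO}.
\end{equation}
For $\eta\in L^2_{loc}(\C\times\R)$ vanishing for large $|x|$, define
$I_k\eta=\Pi_*(E_k\eta)$. We claim that
\begin{equation}\label{isom}
(I_k\eta,I_k\eta')_\Omega\longrightarrow\int_\Sigma\eta\,\overline{\eta'} .
\end{equation}
The left side is the finite sum
$\sum_j2^j((E_k\eta)\circ\gamma^j,E_k\eta')_{\tO}$. By (c), the term $j=0$ has
the stated limit. In the other terms, (a) and (c) allow us to restrict $\eta$
and $\eta'$ to $\Sigma$ and then to replace $\tO$ by $\{\nu>0\}$. Integration in
$v$ now produces $e^{i(2^j-1)\tau t}$ times a uniformly bounded function of
$\zeta$. So these terms tend to zero, by the Riemann--Lebesgue lemma in $t$ and
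dominated convergence in $\zeta$.

Let $g_k$ be bounded in $L^2(\Omega)$. By \eqref{isom} and a diagonal argument,
there are a subsequence and a function $g_\infty\in L^2(\C\times\R)$, vanishing
off $\Sigma$, such that $(g_k,I_k\eta)\to(g_\infty,\eta)$ for all $\eta$ as
above. We call $g_\infty$ the \emph{profile} of $g_k$, and we pass to
subsequences without comment.

\smallskip
\emph{Step 2. Sobolev bounds make profiles decay.}
We claim that
\begin{equation}\label{decay}
\|g_k\|\lesssim1\ \text{ and }\ \|g_k\|_{s_0}\lesssim\tau^{s_0}
\quad\Longrightarrow\quad e^{\sigma x}g_\infty\in L^2 .
\end{equation}
Fix $j\ge0$ and $\eta\in C_0^\infty(S_j\cap\{\psi_0<0\})$, and consider the
functional $g\mapsto(g,I_k\eta)$. For large $k$, its norm on $L^2(\Omega)$ is at
most $2\|\eta\|$.

To estimate its norm on $W^1(\Omega)$, use \eqref{push} and insert a cutoff in
$\nu$ that equals $1$ near $\nu=0$. The error is exponentially small, and we can
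arrange that $\tO$ coincides with $\{\nu>0\}$ near the support. Since
$\partial_tE_k=i\tau E_k$,
\[
E_k\eta=\frac1{i\tau}\,\partial_t\Bigl(E_k\Bigl(\eta-\frac{\eta_t}{i\tau}\Bigr)\Bigr)
-\frac1{\tau^2}E_k\eta_{tt}.
\]
Integrate by parts in $t$, and use
$|\partial_t(g\circ\Pi)|\le e^{-x}|\nabla g|\circ\Pi$. This shows that the norm
on $W^1(\Omega)$ is at most $C2^{-j}\tau^{-1}\|\eta\|+O(\tau^{-2})$, with $C$
independent of $j$ and $\eta$. Interpolating and letting $k\to\infty$, we get
$|(g_\infty,\eta)|\lesssim2^{-js_0}\|\eta\|$. The set $\{\psi_0=0\}$ has measure
zero, so $\|g_\infty\|_{L^2(S_j)}\lesssim2^{-js_0}$. Since $\sigma<s_0$, this
proves \eqref{decay}.

\smallskip
\emph{Step 3. The limit problem.}
Let $f(x)=2\kappa(x)-2\kappa(x+p)$, and put
\[
f_k=I_kf,\qquad\alpha_k=N\dbar f_k .
\]
Then $\dbar f_k=\frac12(I_kf')\,d\bar\zeta$ and $\dbarstar\alpha_k=f_k-Pf_k$. By
(a), $f_k$ and $\dbar f_k$ are $O(1)$ in $L^2$ and $O(\tau)$ in $W^1$. So they
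are $O(\tau^{s_0})$ in $W^{s_0}$, and $\alpha_k$ and $\dbarstar\alpha_k$ are
bounded in $L^2$.

The fields $L$ and $e^x\partial_\omega$ descend to a smooth frame on
$\overline\Omega$. Write the $(1,0)$ vector field that has the same Euclidean
coefficients as $\alpha_k$ in the form $u_kL+u_k'e^x\partial_\omega$. Then
\[
(\dbarstar\alpha_k,H)=(u_k,\bar LH)+(u_k',e^x\partial_{\bar\omega}H),
\qquad H\in C^\infty(\overline\Omega).
\]
Let $u$ be the profile of $u_k$. For $\eta\in C_0^\infty(\C\times\R)$, the
function $\tilde\eta=\eta+i\nu\eta_t$ satisfies
$\partial_{\bar\omega}\tilde\eta=O(\nu)$ and
$\bar L\tilde\eta=\bar L\eta+O(\nu)$. Take $H=\Pi_*(E_k\tilde\eta)$. The
functions $E_k$ and $\mathcal J$ are holomorphic, and $\nu E_k$ has $L^2$ norm
$O(1/\tau)$ over bounded ranges of $x$. Hence
\[
(\dbarstar\alpha_k,I_k\eta)=(u_k,I_k\bar L\eta)+O(1/\tau).
\]
So the profile of $\dbarstar\alpha_k$ equals $-Lu$, as a distribution on all of
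$\C\times\R$. In particular, $u\in\cH$. By \eqref{isom}, the profile of $Pf_k$
is $f1_\Sigma+Lu$.

Now let $\eta\in\cH$ have compact support. Then $\eta$ and $L\eta$ are supported
in the closed set $\Sigma$. The function $F_k=\mathcal J\cdot(Pf_k\circ\Pi)$ is
holomorphic on $\tO$. On a level set of $\nu$ with $0<\nu<\nu_0$, it is therefore
smooth near the support of $\eta$ and annihilated by the tangential field
$\bar L$. So on each such level set,
\[
0=\int F_k\,\overline{L(E_k\eta)}\,dx\,dy\,dt
=\int F_k\,\overline{(E_kL\eta+\eta LE_k)}\,dx\,dy\,dt .
\]
Integrate over $0<\nu<\nu_0$. By (b), the term with $LE_k$ tends to zero, and by
(a), the region $\nu\ge\nu_0$ is negligible. Thus $(Pf_k,I_kL\eta)\to0$, which
means that
\[
(Lu,L\eta)=-(f,L\eta)=(\bar Lf,\eta)=\bigl(\kappa'(x)-\kappa'(x+p),\eta\bigr).
\]
That is, $u$ satisfies \eqref{dirichlet}.

If $N$ is bounded on $W^{s_0}$, then $\|u_k\|_{s_0}\lesssim\tau^{s_0}$, and
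\eqref{decay} gives $e^{\sigma x}u\in L^2$. If $P$ is bounded on $W^{s_0}$, then
$\|\dbarstar\alpha_k\|_{s_0}\lesssim\tau^{s_0}$, and \eqref{decay} gives
$e^{\sigma x}Lu\in L^2$. Both conclusions contradict Proposition~\ref{slow}.
This proves part (2), and with it Theorem~\ref{main}. \qed

\medskip
\noindent{\bf Remark 1.}
The loss in part (1) is arbitrarily small because the gaps between the windows
are short on a logarithmic scale: $n_{k+1}/n_k\to1$. We do not know whether a
globally regular $\dbar$-Neumann operator can lose a fixed positive number of
derivatives.

\section{Appendix}

Here we prove Lemma~\ref{comm}. We treat the upper signs; for the lower signs,
replace $b$ by $-b$. Fix $(x,y,\rho)$ with $0\le x\le p$, and suppress these
variables. All estimates are uniform in them, and in $k_0$ and $J$.

Put $e(\tau,\xi)=\exp(b(\tau)-b(\xi))-1$. For some $M$ depending only on $s$,
\begin{equation}\label{kernel}
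|e(\tau,\xi)|+|\xi e(\tau,\xi)-\tau b'(\tau)(\tau-\xi)|
\lesssim\langle\tau-\xi\rangle^M\langle\tau\rangle^{-3/4}.
\end{equation}
If $|\tau-\xi|\le\frac12\langle\tau\rangle^{1/2}$, this follows from Taylor's
formula and Lemma~\ref{weight}(2) with $\epsilon=1/8$. Otherwise
$\langle\tau\rangle+\langle\xi\rangle\lesssim\langle\tau-\xi\rangle^2$, and it
follows from the polynomial bounds in Lemma~\ref{weight}(1) and (2). The left
side of \eqref{kernel} vanishes unless $\max\{|\tau|,|\xi|\}\ge2^{n_{k_0}-1}$,
and in that case $\langle\tau\rangle\langle\tau-\xi\rangle\gtrsim2^{n_{k_0}}$.
So the right side may be replaced by
\[
o(1)\langle\tau-\xi\rangle^{M+1}\langle\tau\rangle^{-1/2}.
\]

Constants commute with $\Lambda$, so we may assume that $c$ has compact support.
After Fourier transformation in $t$, the operator $\Lambda c\Lambda^{-1}-c$ has
kernel $(2\pi)^{-1}\hat c(\tau-\xi)e(\tau,\xi)$. Since $\hat c$ decays rapidly,
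Young's inequality gives \eqref{comm0}.

In the same way, $\Lambda c_j\partial_t\Lambda^{-1}-c_j\partial_t$ has kernel
$(2\pi)^{-1}\hat c_j(\tau-\xi)\,i\xi e(\tau,\xi)$. By \eqref{kernel}, it differs
from the operator $\beta\mapsto D_tb'(D_t)(\beta\,\partial_tc_j)$ by an operator
of norm $o(1)$ on $L^2$. By Lemma~\ref{weight}(1) and (2),
$|\tau b'(\tau)|\le o(1)\langle\tau\rangle^{\epsilon_0}$. Therefore
\[
\|(\Lambda c_j\partial_t\Lambda^{-1}-c_j\partial_t)\beta\|\le o(1)|||\beta|||.
\]
The operators $\partial_y$, $e^x\partial_\rho$, $V_0$, and $V_4$ commute with
$\Lambda$, while $\Lambda\partial_x\Lambda^{-1}=\partial_x-b_x$. This proves
\eqref{comm1} for $A=V_j$. The general case follows from \eqref{comm0} and the
identity
\[
\Lambda A_jV_j\Lambda^{-1}-A_jV_j
=\Lambda A_j\Lambda^{-1}(\Lambda V_j\Lambda^{-1}-V_j)
+(\Lambda A_j\Lambda^{-1}-A_j)V_j .
\]
\qed

\end{document}
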